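\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,array,enumerate,url}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}

\newcommand{\qn}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\A}{\mathrm{A}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\begin{center}{\Large\sc Rhombic tableaux and hidden monotonicity\\[2pt] in the ASEP and the six-vertex model}\end{center}
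\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Hall--Littlewood line ensemble of the asymmetric simple exclusion process (ASEP) is not monotone, and neither is the six-vertex model when $\Delta>1/2$. We apply weight-preserving flips, in the language of Mandelshtam and Viennot, to objects which we call rhombic gap tableaux, and obtain monotone descriptions of both. For every asymmetry $q\ge0$, the ASEP with step initial condition is the first curve of an explicit Gibbsian line ensemble that is monotone and satisfies the FKG lattice condition. For the six-vertex model on a cylinder with horizontal field $z$, the heights in a row satisfy the lattice condition exactly when $2\Delta\le z+z^{-1}$. For $\Delta\ge0$ in this range we deduce a logarithmic lower bound, at every density, on the variance of the height along a free boundary.
\end{abstract}

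\section{Introduction}

In the asymmetric simple exclusion process (ASEP) on $\Z$, each particle jumps one step right at rate $1$ and one step left at rate $q\ge0$, and jumps onto occupied sites are suppressed. We start from the step configuration, in which the sites $i\le0$ are occupied. The height $h_t(i)$ is the number of particles to the right of $i$ at time $t$. Thus $h_t$ lies in the countable set $\cS$ of functions $h:\Z\to\Z$ with $h(i-1)-h(i)\in\{0,1\}$ that differ from $h_0(i)=\max(-i,0)$ at finitely many sites. Write $\mu_t$ for its law.

Since the work of Corwin and Hammond \cite{CH14}, a standard way to study a random interface has been to make it the first of a sequence of curves with a local resampling rule. Such a sequence is a \emph{Gibbsian line ensemble}. The method relies on \emph{monotonicity}: raising the boundary data should raise the resampled curves in the stochastic order. The usual source of monotonicity is the FKG \emph{lattice condition}
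\begin{equation}\label{lattice}
\Phi(H\vee H')\,\Phi(H\wedge H')\ge\Phi(H)\,\Phi(H'),
\end{equation}
where $\Phi$ is the weight of a height function and $\vee,\wedge$ are the pointwise maximum and minimum.

Building on Borodin, Bufetov and Wheeler \cite{BBW16}, Corwin and Dimitrov found an ensemble for the ASEP, and showed that it lacks this property.

\begin{thm}[Corwin--Dimitrov \cite{CD18}]
Let $0<q<1$. On any finite interval, $h_t$ is the first curve of an ensemble of ordered lattice paths whose Gibbs weight has a factor $1-q^k$ for each step at which the gap between consecutive curves drops from $k$ to $k-1$. This resampling rule is not monotone.
\end{thm}

They developed a weaker substitute for monotonicity, and the same difficulty had to be overcome in \cite{ACH24}. This leaves the question of whether the ASEP has a monotone ensemble at all. Our main theorem answers it. Put $[k]_q=1+q+\dots+q^{k-1}$, and for $h,h'\in\cS$ let
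\[
T(h,h')=\prod_{i\in\Z}\,[\,h'(i)-h(i)+1\,]_q\quad\text{if }h\le h',\qquad T(h,h')=0\quad\text{otherwise.}
\]

\begin{thm}\label{main}
Let $q\ge0$ and $t>0$. There is a random sequence $h^1\le h^2\le\cdots$ in $\cS$ such that, for every $r\ge1$,
\begin{equation}\label{law}
\Pr(h^1,\dots,h^r)=e^{-(r-1)(1+q)t}\,T(h^1,h^2)\cdots T(h^{r-1},h^r)\,\mu_t(h^r).
\end{equation}
In particular $h^1$ has the law of the ASEP at time $t$. Moreover:
\begin{enumerate}[(i)]
\item Given all but finitely many of the heights $h^j(i)$, each admissible choice of the remaining ones has probability proportional to the product of the factors $[\,h^{j+1}(i)-h^j(i)+1\,]_q$ that involve them.
\item This conditional law is stochastically increasing in the given heights.
\item The law \eqref{law} satisfies the lattice condition. In particular $\mu_t$ does.
\end{enumerate}
\end{thm}

The six-vertex model presents the same obstacle. Each edge of a square grid on a cylinder of circumference $N\ge3$ is empty or occupied. At each vertex, the top and left edges contain as many occupied edges as the bottom and right edges. A vertex has weight $a$ if its four edges agree, $b$ if exactly two opposite edges are occupied, and $c$ otherwise. Each occupied horizontal edge has weight $z$. All four weights are positive, and
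\[
\Delta=\frac{a^2+b^2-c^2}{2ab}.
\]
The number $n$ of occupied vertical edges is the same in every row, and we fix $0<n<N$. A row $\theta\in\{0,1\}^N$ is encoded by any function $H:\Z\to\Z$ with $H(i)-H(i-1)=\theta_{i\bmod N}$. We regard a function of $\theta$ as a function of $H$, with the additive constant left free.

The local weights satisfy \eqref{lattice} only when $c\ge\max(a,b)$, which forces $\Delta\le1/2$. Arguments based on the FKG inequality, such as those of \cite{DKMO24,DKLM26,Rya26}, all stay within this range. For a single row we find the exact range. By the \emph{row law} we mean the law of a row of the torus, in the limit of infinitely many rows.

\begin{thm}\label{rows}
The row law satisfies the lattice condition for all $N$ and $n$ if and only if
\[
2\Delta\le z+z^{-1}.
\]
\end{thm}

The new part is $\Delta>1/2$. The theorem covers the ground state of the XXZ chain for every $\Delta\le1$ and every magnetization. For $\Delta>1$, equality holds at the stochastic point, where Bukman and Shore \cite{BS95} located the end of the liquid phase (see also \cite{Agg22}).

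As an application, consider a cylinder whose bottom row is fixed and whose top row is unconstrained. The \emph{free boundary law} is the law of the top row in the limit of infinitely many rows.

\begin{thm}\label{rough}
Suppose $0\le2\Delta\le z+z^{-1}$. Under the free boundary law, for $1\le\ell\le N/4$,
\[
\Var\big(H(\ell)-H(0)\big)\ \ge\ \frac{\sin(\pi n/N)}{32\pi^2}\,\log_2\ell .
\]
\end{thm}

In the bulk, at zero slope and with $a=b=1$, logarithmic variance is known for $1\le c\le2$ \cite{DKMO24}. Convergence to the Gaussian free field is proved for $\sqrt3\le c\le2$ in \cite{DKLM26} and for $0<c\le2$ in the preprint \cite{OAI26}. Nonzero slopes are treated in \cite{GMT20} for $\Delta$ near $0$. Theorem \ref{rough} allows every density and includes ferroelectric weights. It is only a lower bound, and we do not prove it for rows in the bulk.

Our method is phrased in the language of the rhombic alternative tableaux of Mandelshtam and Viennot \cite{MV15}. They add a third kind of strip to a Young diagram, and show by flipping hexagons that the total weight does not depend on where that strip is placed. We add a strip whose edges record the gaps between two height functions. The flips show that this strip preserves the law we are studying, so we may add arbitrarily many copies of it and read off the properties of the law from the strips alone. Our tile weights are the classical higher spin solution of the Yang--Baxter equation \cite{KRS81}. Bufetov, Mucciconi and Petrov \cite{BMP21} observed that its spin parameter has no effect on the first curve. The new step is to choose the spin so that the weights split into log-concave factors.

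Section \ref{sec_tab} defines the tableaux and proves their invariance under flips. Theorem \ref{main} is proved in Section \ref{sec_asep}, and Theorems \ref{rows} and \ref{rough} in Section \ref{sec_cyl}.

\section{Rhombic gap tableaux}\label{sec_tab}

Throughout this section $\Delta>-1$. For real $y$ put
\[
\qn{y}=\frac{\sin\gamma y}{\sin\gamma}\ \ (\Delta=\cos\gamma,\ 0<\gamma<\pi),\qquad
\qn{y}=y\ \ (\Delta=1),\qquad
\qn{y}=\frac{\sinh\gamma y}{\sinh\gamma}\ \ (\Delta=\cosh\gamma,\ \gamma>0).
\]
In each case $\qn{\cdot}$ is odd, $\qn1=1$, and
\begin{equation}\label{addition}
\qn{p+r}\qn{p'+r}-\qn{p}\qn{p'}=\qn{r}\qn{p+p'+r}.
\end{equation}
Let $\kappa>0$ be the derivative of $\qn{y}$ at $y=0$. Its derivative at $y=1$ is $\kappa\Delta$.

\subsection{Definition of the tableaux}

Draw a word in $\{\D,\E,\A\}$ as a path, with one edge direction for each letter. Each of the exchanges
\[
\D\E\to\E\D,\qquad \A\D\to\D\A,\qquad \A\E\to\E\A
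\]
moves the path across a rhombus, which we call a DE, AD or AE \textbf{tile}. The two old edges are the \textbf{inputs} of the tile and the two new edges are its \textbf{outputs}. A sequence of exchanges produces a \textbf{tiling} of the region between two paths.

Fix real numbers $s,u,v$ and put $\tau=u-v$. Let $J$ be either $\infty$ or a positive integer with $\qn{J+2s}=0$.

\begin{defn}
A \textbf{rhombic gap tableau} is a tiling in which each D-edge and E-edge is labeled $0$ or $1$, and each A-edge is labeled by an integer in $[0,J]$, called a \textbf{gap}. We require the following.
\begin{enumerate}[i.]
\item In a DE tile, the inputs and the outputs have the same sum.
\item In an AD or AE tile with inputs $k,\theta'$ and outputs $\theta,k'$, the gaps satisfy $k'=k+\theta-\theta'$.
\end{enumerate}
\end{defn}

\begin{defn}\label{weights}
The \textbf{weight} of a tableau is the product of the weights of its tiles. Reading labels in the order of the path, a DE tile has weight
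\[
\qn{\tau+1}\ \text{ for }00\to00,\ 11\to11;\qquad 1\ \text{ for }10\to10,\ 01\to01;\qquad \qn{\tau}\ \text{ for }10\to01,\ 01\to10 .
\]
We write $R$ for this $4\times4$ matrix. An AD tile has weight $L_u(\theta,\theta';k)$ and an AE tile has weight $L_v(\theta,\theta';k)$, where
\[
\begin{array}{c|cccc}
(\theta,\theta')&(0,0)&(1,1)&(1,0)&(0,1)\\ \hline
L_u(\theta,\theta';k)&\qn{k+s-u}&\qn{k+s+u}&\qn{k+2s}&\qn{k}
\end{array}
\]
\end{defn}

These formulas give weight $0$ to a step that takes the gap out of $[0,J]$. In all matrices below, outputs index the rows and inputs index the columns.

\subsection{Independence of tilings}

The hexagon between the paths $\A\D\E$ and $\E\D\A$ has two tilings, according to whether the DE tile is placed last or first. Replacing one by the other is a \textbf{flip}.

\begin{prop}\label{flip}
A flip does not change the total weight of the tableaux with given boundary labels.
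\end{prop}

\begin{proof}
It is enough to treat the hexagon itself. Fix its input gap $k$ and put $y=k+s$. For $\theta,\theta'\in\{0,1\}^2$ let
\[
X(\theta|\theta')=L_u(\theta_1,\theta_1';k)\,L_v(\theta_2,\theta_2';k+\theta_1-\theta_1'),
\]
and let $Y$ be the same matrix with $u$ and $v$ exchanged. We must show that $RX=YR$.

If $\theta$ and $\theta'$ both lie in $\{00,11\}$, then $X(\theta|\theta')$ is symmetric in $u,v$, and both sides equal $\qn{\tau+1}X(\theta|\theta')$.

Suppose exactly one of them lies in $\{00,11\}$. Then all terms share a factor $\qn{k+2s}$ or $\qn{k}$. What remains is one of the following two cases of \eqref{addition}:
\[
\text{(I)}\ \ \qn{\tau+1}\qn{p+1}=\qn{\tau}\qn{p}+\qn{p+\tau+1},\qquad
\text{(II)}\ \ \qn{\tau+1}\qn{p}=\qn{\tau}\qn{p+1}+\qn{p-\tau}.
\]
For instance, the entry $10|00$ reads $\qn{y+1-v}+\qn\tau\qn{y-u}=\qn{\tau+1}\qn{y+1-u}$. The eight entries are as follows.
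\[
\begin{array}{c|cccc}
\text{entries given by (I)}&10|00&10|11&00|01&11|01\\
p&y-u&y+v-1&y-u-1&y+v\\ \hline
\text{entries given by (II)}&01|00&01|11&00|10&11|10\\
p&y-v&y+u-1&y-v-1&y+u
\end{array}
\]

Finally, put $P_k=\qn{k+1}\qn{k+2s}$. On the rows and columns $10,01$ we have
\[
X=\begin{pmatrix}\qn{y+u}\qn{y-v}&P_k\\ P_{k-1}&\qn{y-u}\qn{y+v}\end{pmatrix},\qquad
R=\begin{pmatrix}1&\qn\tau\\ \qn\tau&1\end{pmatrix},
\]
and $Y$ is $X$ with its diagonal entries exchanged. The off-diagonal entries of $RX$ and $YR$ agree. The diagonal entries agree provided that
\[
\qn{y+u}\qn{y-v}-\qn{y-u}\qn{y+v}=\qn\tau\,(P_k-P_{k-1}),
\]
and by \eqref{addition} both sides equal $\qn\tau\qn{2y}$.
\end{proof}

We also need an infinitesimal form of the flip, obtained as in Sutherland \cite{Sut70}. For $z>0$ let $M_i$ be the matrix that acts on the labels in positions $i,i+1$, with nonzero entries
\[
M_i(10|01)=z,\qquad M_i(01|10)=z^{-1},\qquad M_i(10|10)=M_i(01|01)=-\Delta .
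\]
Consider a strip of AD tiles whose first and last gaps are fixed. Let $U(\theta,\theta')$ be the product of the factors $z^{k_i}L_u(\theta_i,\theta'_i;k_{i-1})$, where $k_i$ is the output gap of the $i$th tile, and let it be $0$ if there is no such tableau. Define $U^{(i)}$ in the same way, with the $i$th factor replaced by its derivative in $u$.

\begin{lem}\label{hat}
If $i$ and $i+1$ are tiles of the strip, then $\kappa\,(M_iU-UM_i)=U^{(i+1)}-U^{(i)}$.
\end{lem}

\begin{proof}
The matrix $M_i$ preserves $\theta_i+\theta_{i+1}$, so we may fix all gaps except $k_i$ and consider only these two tiles. For $z=1$ we have $R/\qn{\tau+1}=I+\kappa\tau M_i+O(\tau^2)$. The claim follows by dividing $RX=YR$ by $\qn{\tau+1}$ and differentiating in $u$ at $u=v$. Since $k_i=k_{i-1}+\theta_i-\theta_i'$, conjugating by the diagonal matrix $z^{\theta_i}$ gives the general case.
\end{proof}

\subsection{Log-concave weights}

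We call $\varphi:\Z\to[0,\infty)$ \textbf{log-concave} if its support is an interval and $\varphi(j)^2\ge\varphi(j-1)\varphi(j+1)$ for all $j$.

\begin{defn}\label{tuned}
The parameters are \textbf{tuned} if $s=1-\sigma/2$, $u=\sigma/2$ and $v=-\sigma/2$, where either
\begin{enumerate}[(a)]
\item $\Delta\ge1$, $\ 0\le\sigma<1$ and $J=\infty$; or
\item $0<\Delta<1$, $\ \sigma=\lceil\pi/\gamma\rceil-\pi/\gamma$ and $J=\lceil\pi/\gamma\rceil-2$.
\end{enumerate}
\end{defn}

In case (b) we have $J\ge1$ and $J+2s=\pi/\gamma$, so $\qn{J+2s}=0$ as required.

\begin{lem}\label{factor}
For tuned parameters there are log-concave functions $f$ and $g$, with supports $[0,J+1]$ and $[0,J]$, such that for $0\le k\le J$ and $k'=k+\theta-\theta'$,
\[
L_u(\theta,\theta';k)=f(k+\theta)\,g(k'),\qquad L_v(\theta,\theta';k)=f(k+1-\theta')\,g(k').
\]
\end{lem}

\begin{proof}
On the stated supports, put
\[
f(j)=\prod_{i=1}^{j}\frac{\qn{i}}{\qn{i-\sigma}},\qquad g(j)=\frac{\qn{j+1-\sigma}}{f(j)} .
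\]
Then $f(j)g(j)=\qn{j+1-\sigma}$ and $f(j)g(j-1)=\qn{j}$. In the order of Definition \ref{weights}, the values of $L_u$ are $\qn{k+1-\sigma}$, $\qn{k+1}$, $\qn{k+2-\sigma}$, $\qn{k}$, and for $L_v$ the first two are exchanged. This gives both factorizations.

The function $\qn{y}$ is positive and has concave logarithm on $(0,\infty)$ in case (a), and on $(0,\pi/\gamma)$ in case (b). All arguments in the definitions of $f$ and $g$ lie in this interval. Since $\sigma\ge0$ and $1-\sigma\ge0$, the ratios
\[
\frac{f(j)}{f(j-1)}=\frac{\qn{j}}{\qn{j-\sigma}},\qquad \frac{g(j)}{g(j-1)}=\frac{\qn{j+1-\sigma}}{\qn{j}}
\]
are nonincreasing in $j$.
\end{proof}

\begin{example}
Let $q>0$, and take $z=\sqrt q$, $\Delta=(z+z^{-1})/2$ and $\sigma=0$. Then
\begin{equation}\label{qtile}
z^{k'}L_u(\theta,\theta';k)=z^{k'}\qn{k'+1}=[k'+1]_q .
\end{equation}
Summing over $\theta'$ gives two bidiagonal matrices in $(k,k')$, which we call $D$ for $\theta=1$ and $E$ for $\theta=0$. They satisfy $DE=qED+D+E$. This is the Matrix Ansatz relation of \cite{DEHP93}, from which the tableaux of \cite{MV15} are built.
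\end{example}

\section{A monotone line ensemble for the ASEP}\label{sec_asep}

We first collect some standard facts. Here $\Phi:\Z^{\Lambda}\to[0,\infty)$ with $\Lambda$ finite, and a function on a sublattice is extended by zero.

\begin{lem}\label{tools}
\begin{enumerate}[(a)]
\item If $\varphi$ is log-concave and $x,x'\in\Lambda$, then $\varphi(H(x)-H(x'))$ satisfies \eqref{lattice}. Products and pointwise limits preserve \eqref{lattice}.
\item Summing over some of the coordinates preserves \eqref{lattice}, provided the sums are finite.
\item Suppose $\Phi$ satisfies \eqref{lattice}. Let $\xi\le\xi'$ be boundary values on a subset of $\Lambda$, each of finite positive mass. Then the conditional law given $\xi$ is stochastically smaller than that given $\xi'$.
\item Suppose in addition that $\Phi(H+1)=\Phi(H)$ for all $H$ and that $\xi'\le\xi+1$. Then for any $x$, the two conditional laws of the height at $x$ can be coupled so that $H'(x)-H(x)\in\{0,1\}$.
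\end{enumerate}
\end{lem}

\begin{proof}
For (a), passing from $H,H'$ to $H\vee H',H\wedge H'$ replaces the two arguments of $\varphi$ by two numbers between them with the same sum. Part (b) is an instance of the four functions theorem \cite{AD78}: if nonnegative functions on a distributive lattice satisfy $\Phi_1(H)\Phi_2(H')\le\Phi_3(H\vee H')\Phi_4(H\wedge H')$, then $\sum\Phi_1\sum\Phi_2\le\sum\Phi_3\sum\Phi_4$. Part (c) is Holley's inequality \cite{Hol74}, another instance of that theorem. For (d), apply (c) to $\xi\le\xi'\le\xi+1$ and use the quantile coupling.
\end{proof}

We begin in discrete time. Let $W$ be a word with $n$ D's and $N-n$ E's, and let $W_0=\D^n\E^{N-n}$. The region between $W_0$ and $W$ is a Young diagram made of DE tiles. Label $W_0$ by $1^n0^{N-n}$ and add the tiles one at a time. Each tile changes $10$ to $01$ with probability $b_1$, changes $01$ to $10$ with probability $b_2$, and otherwise leaves the labels as they are. This is the stochastic six-vertex model \cite{BCG16}. Let $P_W$ be the law of the labels $\theta$ on $W$. As before, we view it as a function of heights $H(0),\dots,H(N)$ with increments $\theta_i$ and a free additive constant.

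\begin{thm}\label{discrete}
If $b_1+b_2\le1$, then $P_W$ satisfies the lattice condition for every word $W$.
\end{thm}

\begin{proof}
By continuity we may assume that $b_1,b_2>0$ and $b_1+b_2<1$.

\emph{Reduction to tableaux.} Put $b=\sqrt{b_1b_2}$, $c=\sqrt{(1-b_1)(1-b_2)}$ and $\Delta=(b_1+b_2)/2b\ge1$. Then $b<c$, so there is $\sigma\in(0,1)$ with $\qn\sigma=b/c$. Since $c^2=1+b^2-2\Delta b$ and $\Delta b<1$,
\[
\qn{\sigma+1}=\Delta\qn\sigma+\sqrt{1+(\Delta^2-1)\qn\sigma^2}=\frac{\Delta b+(1-\Delta b)}{c}=\frac1c .
\]
Take the tuned parameters with this $\sigma$, so that $\tau=\sigma$. The three weights of a DE tile are then proportional to $1,c,b$. Let $Z_W(\theta)$ be the total weight of the tableaux on the Young diagram with input $1^n0^{N-n}$ and output $\theta$.

In any such tableau, the number of tiles $10\to01$ minus the number of tiles $01\to10$ is $I_1=\sum_i i\theta_i-\binom{n+1}2$. A tile $10\to10$ moves a $1$ from a D-edge to an E-edge, and a tile $01\to01$ does the reverse. So the difference between the numbers of these two kinds of tile is $I_2=\sum_{i:W_i=\E}\theta_i$. Therefore
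\[
P_W(\theta)\ \propto\ Z_W(\theta)\Big(\frac{b_1}{b_2}\Big)^{I_1/2}\Big(\frac{1-b_1}{1-b_2}\Big)^{I_2/2}.
\]
Both $I_1$ and $I_2$ are affine in $H$, so it suffices to prove \eqref{lattice} for $Z_W$.

\emph{Adding a strip.} Let $T_W(\theta,\theta')$ be the weight of the strip of tiles leading from $\A W$ to $W\A$, with first and last gap $0$. If the heights of $\theta$ and $\theta'$ satisfy $H(0)=H'(0)$, the gaps are $k_i=H(i)-H'(i)$. So $T_W(\theta,\theta')=0$ unless $H\ge H'$, and $T_W$ is triangular. Let $e_W$ be the unit vector at the labeling that puts $1$ on the D-edges of $W$ and $0$ on its E-edges. The diagonal entry of $T_W$ at $\theta$ is $\qn{1-\sigma}^d$, where $d$ is the number of positions in which $\theta$ differs from that labeling. As $0<\qn{1-\sigma}<1$, the eigenvalue $1$ is algebraically simple and all the others lie in $(0,1)$.

The labeling $1^n0^{N-n}$ has the largest possible heights, so $T_{W_0}e_{W_0}=e_{W_0}$. Now $T_WZ_W$ is the weight of the Young diagram with a strip attached along $W$. One flip for each cell carries the strip across the diagram to $W_0$, where it has no effect. By Proposition \ref{flip},
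\[
T_WZ_W=Z_W .
\]
The vectors $T_W^{\,r}e_W$ converge to an eigenvector for the eigenvalue $1$, whose coefficient on $e_W$ is $1$. Hence $Z_W$ is a positive multiple of $\lim_r T_W^{\,r}e_W$.

\emph{The lattice condition.} By Lemma \ref{factor}, the weight of the strip is
\[
\mathbf 1_{H(0)=H'(0)}\prod_{i=1}^N g\big(H(i)-H'(i)\big)\prod_{i:W_i=\D}f\big(H(i)-H'(i-1)\big)\prod_{i:W_i=\E}f\big(H(i-1)+1-H'(i)\big).
\]
By Lemma \ref{tools}(a), this satisfies \eqref{lattice} as a function of the pair $(H,H')$. By Lemma \ref{tools}(b), $T_W$ therefore preserves the lattice condition. The vector $e_W$ is the indicator of a chain of height functions, so it satisfies \eqref{lattice}. Hence so does $Z_W$.
\end{proof}

\subsection{Proof of the main theorem}

Let $\cL$ be the generator of the ASEP acting on measures, so that $\cL(h,h')$ is the rate from $h'$ to $h$ when $h\ne h'$. Let $\delta$ be the unit mass at $h_0$.

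\begin{prop}\label{eigen}
We have $T\cL=(\cL+1+q)\,T$ and $T\mu_t=e^{(1+q)t}\mu_t$.
\end{prop}

\begin{proof}
Each entry of the first identity is polynomial in $q$, so we may assume $q>0$ and use the parameters of \eqref{qtile}. Let $\theta,\theta'$ be the occupation variables of $h,h'$. The gaps $k_i=h'(i)-h(i)$ satisfy $k_i=k_{i-1}+\theta_i-\theta'_i$. So $T(h,h')$ is the weight $U(\theta,\theta')$ of a strip on the sites $-m,\dots,m$ with end gaps $0$, for all large $m$.

Every state has one more adjacent pair $10$ than $01$. Comparing entries gives
\[
\cL=z\sum_iM_i-\frac{1-q}2\,I .
\]
Now sum Lemma \ref{hat} over $-m\le i<m$. The tile at $m$ has weight $\qn{1-u}$ and the tile at $-m$ has weight $\qn{1+u}$, with $u=0$. So $U^{(m)}=-\kappa\Delta U$ and $U^{(-m)}=\kappa\Delta U$ at the entry in question. Thus $\cL T-T\cL=-2z\Delta\,T=-(1+q)T$.

Put $|h|=\sum_i(h(i)-h_0(i))$. A state $h$ is a Young diagram with $|h|$ cells, and jumps occur at its corners. So its total jump rate is $O(\sqrt{|h|+1})$, and the chain does not explode. The vector $\cL^k\delta$ is supported on $|h|\le k$, and hence $\|\cL^k\delta\|_1\le C^k\sqrt{k!}$ for a constant $C$. The same bound holds for the chain killed on leaving a finite set. Letting that set grow gives $\mu_t=\sum_kt^k\cL^k\delta/k!$.

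Since $T(h,h')\le(1+q)^{|h'|}$, we may apply $T$ to this series term by term. We have $T\delta=\delta$, because $h_0$ is the least element of $\cS$. Therefore
\[
T\mu_t=\sum_{k\ge0}\frac{t^k}{k!}(\cL+1+q)^k\delta=e^{(1+q)t}\mu_t. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\mu_t>0$ on $\cS$. By Proposition \ref{eigen},
\[
e^{-(1+q)t}\,T(h,h')\,\mu_t(h')/\mu_t(h)
\]
is a transition probability from $h$ to $h'$. The Markov chain with these transitions and initial law $\mu_t$ satisfies \eqref{law}. Part (i) follows from \eqref{law} with $r$ large, together with the Markov property.

The function equal to $[k+1]_q$ for $k\ge0$ and to $0$ otherwise is log-concave, since $[k+1]_q^2-[k]_q[k+2]_q=q^k$. So is the indicator of $\{0,1\}$, which constrains the increments of each curve. Part (ii) now follows from Lemma \ref{tools}(a) and (c). For the same reason $T(h,h')$ satisfies \eqref{lattice} in the pair $(h,h')$. To prove (iii), it remains to show that $\mu_t$ satisfies \eqref{lattice}.

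We use the standard passage from discrete time (see \cite{BCG16,Agg17}). Take $b_1=\varepsilon$, $b_2=q\varepsilon$, $n=2\lfloor t/\varepsilon\rfloor$ and $W=(\E\D)^n$, and identify the $2n$ positions with the sites $-n+1,\dots,n$. Adding the cells of this staircase one antidiagonal at a time amounts to $n$ rounds of updates, applied alternately to all even and all odd bonds of $\Z$. The bonds not covered by an antidiagonal join equal labels and do nothing. Two rounds have transition matrix $I+\varepsilon\cL+O(\varepsilon^2)$, uniformly on any finite set of states. Killing both chains outside a large finite set shows that $\liminf_{\varepsilon\to0}P_W(h)\ge\mu_t(h)$. Both are probability measures, so $P_W\to\mu_t$.

For small $\varepsilon$, Theorem \ref{discrete} applies. If we normalize $H(0)=0$, then $h(i)=n-H(n+i)$, which only exchanges $\vee$ and $\wedge$. Hence $\mu_t$ satisfies \eqref{lattice}.
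\end{proof}

\subsection{Complements: the threshold in discrete time}

The hypothesis of Theorem \ref{discrete} is sharp. Let $0<b_1<1$ and $W=\E\E\D\D$. Summing over the labelings of the four tiles gives
\begin{align*}
P_W(1100)&=(1-b_1)^2(1+b_1b_2),& P_W(0011)&=b_1^4,\\
P_W(1010)&=b_1(1-b_1)\big(1+(1-b_1)(1-b_2)\big),& P_W(0101)&=b_1^3(1-b_1).
\end{align*}
The height functions
\begin{equation}\label{four}
H=(0,1,2,2,2),\qquad H'=(1,1,1,2,3)
\end{equation}
encode $1100$ and $0011$. Their maximum encodes $0101$ and their minimum encodes $1010$. Since
\[
P_W(1010)P_W(0101)-P_W(1100)P_W(0011)=b_1^4(1-b_1)^2(1-b_1-b_2),
\]
the lattice condition fails when $b_1+b_2>1$. By Lemma \ref{tools}, $P_W$ is then not a marginal of any ensemble whose weight is a finite product of log-concave functions of height differences.

\section{The six-vertex model on a cylinder}\label{sec_cyl}

In this section indices are taken modulo $N$, and all matrices act on the rows $\theta$ with $n$ ones. Let $M=\sum_{i=1}^NM_i$, for any real $\Delta$ and any $z>0$. For $z=1$, the matrix $-M$ is the XXZ Hamiltonian up to an additive constant. Since $M$ is irreducible with nonnegative off-diagonal entries, its leading eigenvalue is simple. It has a positive right eigenvector $\psi$ and a positive left eigenvector $\psi^*$, both invariant under rotation. Replacing $z$ by $z^{-1}$ transposes $M$, and so does reversing the order of the sites.

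Close a strip of $N$ tiles of type AD into a ring, and set
\[
B(\theta,\theta')=\sum_{k_0=k_N}\ \prod_{i=1}^Nz^{k_i}L_u(\theta_i,\theta'_i;k_{i-1}),
\]
where the sum is over the tableaux on the ring. We assume either that $J<\infty$, or that $\Delta=\cosh\gamma$ with $\gamma\ge0$ and $z<e^{-\gamma}$. In the second case the tile weights and their derivatives in $u$ are $O((k+1)e^{\gamma k})$, so all the sums below converge absolutely. Let $V$ be the transfer matrix of the six-vertex model, with $\theta$ the upper row and $\theta'$ the lower row. The statement about $V$ in the next lemma is due to McCoy and Wu \cite{MW68}.

\begin{lem}\label{commute}
Both $B$ and $V$ commute with $M$.
\end{lem}

\begin{proof}
Lemma \ref{hat} applies to each pair of adjacent tiles of the ring, and the sum over $i$ telescopes to $MB-BM=0$.

Suppose $|\Delta|<1$. Since $(a-\Delta b)^2+b^2\sin^2\gamma=c^2$, there is $y$ with $\cos\gamma y=(a-\Delta b)/c$ and $\qn{y}=b/c$. Then $\qn{y+1}=a/c$. Take $s=-\frac12$, $J=1$ and $u=y+\frac12$. The weights $L_u$ are then the six-vertex weights divided by $c$, with a minus sign whenever $\theta'=0$. So $V=(-1)^{N-n}c^NB$ commutes with $M$. The entries of $MV-VM$ are rational in $a,b,c$ and vanish on an open set, so they vanish identically.
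\end{proof}

The entry $V(\theta,\theta')$ is positive whenever $\theta,\theta'$ have height functions with $0\le H-H'\le1$. This holds when the rows are equal or differ by one adjacent swap. So $V$ is primitive, and the same is true of $B$ for tuned parameters. By Lemma \ref{commute}, $\psi$ and $\psi^*$ are eigenvectors of these matrices. Being positive, they are the Perron vectors. In particular, the row law is proportional to $\psi^*\psi$ and the free boundary law is proportional to $\psi$.

\subsection{The lattice condition for a row}

\begin{proof}[Proof of Theorem \ref{rows}]
Suppose $2\Delta\le z+z^{-1}$. We show that $\psi$ and $\psi^*$ each satisfy \eqref{lattice}, and for this we may assume $z\le1$. If $2\Delta=z+z^{-1}$, both are constant, because a cyclic word has as many adjacent pairs $10$ as $01$.

Let $0<2\Delta<z+z^{-1}$. Take tuned parameters, with $\sigma=0$ if $\Delta\ge1$. Then $B$ is defined. By Lemma \ref{factor}, $(B\Phi)(H)=\sum_{H'}K(H,H')\Phi(H')$, where the sum is over all height functions of rows and
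\begin{equation}\label{kernel}
K(H,H')=\prod_{i=1}^Nf\big(H(i)-H'(i-1)\big)\,g\big(H(i)-H'(i)\big)\,z^{H(i)-H'(i)} .
\end{equation}
We use $H(0),\dots,H(N-1)$ as coordinates, with $H(N)=H(0)+n$. By Lemma \ref{tools}(a) and (b), $B$ and its transpose preserve the lattice condition. Apply their powers to the constant function and normalize. The limits are positive multiples of $\psi$ and $\psi^*$, which therefore satisfy \eqref{lattice}.

Let $\Delta\le0$. The vectors $\psi,\psi^*$ depend only on $\Delta$ and $z$, so we may take $a=b=1$ and $c=\sqrt{2-2\Delta}>1$. Let $g$ be the indicator of $\{0,1\}$, and let $f$ take the values $c^{-1},1,c^{-1}$ at $0,1,2$ and vanish elsewhere. Both are log-concave. The kernel of $V$ is \eqref{kernel} multiplied by $c^N\prod_if(H(i-1)+1-H'(i))$, and the same argument applies to $V$.

For the converse take $N=4$ and $n=2$. Normalize $\psi$ to equal $1$ on the rotations of $1100$, and let $x$ be its value on $1010$ and $0101$. With $w=z+z^{-1}$, the eigenvalue equals both $wx-2\Delta$ and $2w/x-4\Delta$. Hence $wx^2+2\Delta x-2w=0$, and the same equation holds for $\psi^*$. The lattice condition for the pair \eqref{four} requires $x\ge1$, which means $2\Delta\le w$.
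\end{proof}

\begin{cor}
Suppose $2\Delta\le z+z^{-1}$.
\begin{enumerate}[(a)]
\item Under the row law, $X=\theta_1+\dots+\theta_\ell$ has a log-concave distribution for $1\le\ell<N$, and $\Pr(|X-\ell n/N|\ge y)\le2e^{-2y^2/\ell}$ for $y>0$.
\item The vectors $\psi$ and $\psi^*$ attain their maximum at $H(i)=\lfloor ni/N\rfloor$. For $n=N/2$ this is the alternating row.
\end{enumerate}
\end{cor}

\begin{proof}
(a) By Lemma \ref{tools}(b), the marginal weight of $(H(0),H(\ell))$ satisfies \eqref{lattice}. Applying this to $(0,j+1)$ and $(1,j)$ gives log-concavity. By Lemma \ref{tools}(d), once $\theta_1,\dots,\theta_{i-1}$ are given, the two values of $\theta_i$ lead to conditional means of $X$ that differ by at most $1$. The tail bound is then the Azuma--Hoeffding inequality.

(b) We use the familiar argument from Aubry--Mather theory. By \eqref{lattice}, the maximizers are closed under $\vee$. They are also closed under rotation and under adding integers. Let $H$ be a maximizer, and choose $j$ to maximize $H(j)-nj/N$. Then
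\[
\max_{0\le k<N}\big(H(i+k)+\lfloor -kn/N\rfloor\big)=H(j)+\lfloor n(i-j)/N\rfloor
\]
is a maximizer as a function of $i$.
\end{proof}

\subsection{Roughness along a free boundary}

The interactions in \eqref{kernel} form a planar graph, and we now use this. Random variables are \textbf{negatively associated} if any two increasing functions of disjoint sets of them have nonpositive covariance. The first half of the next proof is a disagreement coupling in the spirit of \cite{BM94}, explored along an interface. The second half is the argument of Feder and Mihail \cite{FM92}.

\begin{lem}\label{planar}
Consider a triangulation of a disc by a simple graph, with a log-concave function of the height difference attached to each edge. Suppose the product of these functions defines a probability measure on integer heights modulo constants, after normalization. Orient the boundary edges cyclically, and suppose that the increment $X_e$ along each of them takes at most two values, which are consecutive. Then the $X_e$ are negatively associated.
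\end{lem}

\begin{proof}
Let $e=(x,x')$ be a boundary edge whose increment takes both values $j$ and $j+1$. We construct height functions $H$ and $H'$ with the conditional laws given the values $(0,j)$ and $(0,j+1)$ at $(x,x')$. We reveal vertices one at a time, sampling both heights from their conditional laws given what has been revealed. By Lemma \ref{tools}(d), we can keep $H'-H\in\{0,1\}$ at every revealed vertex. Call this difference the color of the vertex.

The edge $e$ has one end of each color. Enter the triangle containing $e$ and reveal its third vertex. Exactly one other edge of this triangle has ends of both colors. Cross it, and continue in the same way, revealing a vertex whenever it is new. As in the proof of Sperner's lemma, no triangle is entered twice, and the path leaves the disc through a boundary edge $e'\ne e$. This path cuts the vertices into two classes. Let $\Omega$ be the class containing $x'$. Every revealed vertex is an end of a crossed edge, and it has color $1$ exactly when it lies in $\Omega$.

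Each edge between $\Omega$ and its complement has both ends revealed. So $H\mapsto H+\mathbf 1_\Omega$ is a bijection from the extensions of the revealed values of $H$ to those of $H'$, and it multiplies all weights by the same constant. We may therefore finish by sampling $H$ and setting $H'=H+\mathbf 1_\Omega$. This raises $X_e$ by $1$, lowers $X_{e'}$ by $1$, and changes no other boundary increment. Consequently
\begin{equation}\label{onesite}
\Cov(X_e,F)\le0\quad\text{for every increasing function $F$ of the other boundary increments.}
\end{equation}

Conditioning on boundary increments preserves the hypotheses, so we can induct on the number of nonconstant ones. Let $F$ and $G$ be increasing functions of disjoint sets $I$ and $I'$ of nonconstant increments, with $I\neq\emptyset$. Since $\sum_eX_e=0$, \eqref{onesite} shows that $\Cov(X_e,F)\ge0$ for some $e\in I$. Then $\Ex[F\,|\,X_e]$ is nondecreasing in $X_e$, while $\Ex[G\,|\,X_e]$ is nonincreasing by \eqref{onesite}. By this and the induction hypothesis,
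\[
\Cov(F,G)=\Ex\big[\Cov(F,G\,|\,X_e)\big]+\Cov\big(\Ex[F\,|\,X_e],\Ex[G\,|\,X_e]\big)\le0. \qedhere
\]
\end{proof}

The last step uses the slow twist of Lieb, Schultz and Mattis \cite{LSM61}. It is a quantitative form of the principle that bounded fluctuations force a breaking of translation symmetry \cite{AGL01}.

\begin{proof}[Proof of Theorem \ref{rough}]
\emph{Negative association.} By reversing the sites and by continuity of $\psi$, we may assume $z\le1$ and $0<2\Delta<z+z^{-1}$. The free boundary law is then the limit of the normalized columns of $B^r$. By \eqref{kernel}, such a column is the law of row $0$ in a model with heights at the vertices $(i,j)$, $0\le i<N$, $0\le j\le r$. Its edges join $(i,j)$ to $(i-1,j)$, $(i,j+1)$ and $(i-1,j+1)$, and they triangulate an annulus. Horizontal edges carry the indicator of $\{0,1\}$, or of a single value in row $r$. Edges between columns $N-1$ and $0$ have their arguments shifted by $n$. Triangulate the hole by chords of constant weight $1$. Lemma \ref{planar} now applies. Letting $r\to\infty$, we find that $\theta_1,\dots,\theta_N$ are negatively associated under the free boundary law.

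Put $\rho=n/N$. For $d\not\equiv0$ let $C(d)=-\Cov(\theta_0,\theta_d)\ge0$, and let $|d|$ be the cyclic distance from $d$ to $0$. Since $\sum_i\theta_i$ is constant, for any real $\varphi$ we have
\begin{equation}\label{dirichlet}
\Var\Big(\sum_i\varphi(i)\theta_i\Big)=\frac12\sum_{d\not\equiv0}C(d)\sum_i\big(\varphi(i+d)-\varphi(i)\big)^2 .
\end{equation}
In particular $\Var(H(\ell)-H(0))=\sum_dC(d)\min(|d|,\ell)$.

\emph{One scale.} For an integer $1\le m\le N/4$, let
\[
w(m)=\sum_{d\not\equiv0}C(d)\min(|d|^2/m,\ m).
\]
For $p\in\{0,1\}$, let $\varphi_p$ equal $1$ on $[0,p]$, decrease linearly to $0$ at $-m$ and at $p+m$, and vanish elsewhere. Put $X_p=\sum_i\varphi_p(i)\theta_i$, so that $\Ex X_p=\rho(m+p)$. The inner sum in \eqref{dirichlet} has at most $4m$ nonzero terms, each at most $\min(|d|^2/m^2,1)$. Hence $\Var X_p\le2w(m)$. Writing $\mathbf e(x)=\exp(2\pi\sqrt{-1}\,x)$, Taylor's formula gives
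\begin{equation}\label{phase}
\big|\Ex\,\mathbf e(X_p)-\mathbf e(\rho(m+p))\big|\le2\pi^2\Var X_p\le4\pi^2w(m).
\end{equation}

Modulo $1$ we have $X_p\equiv-F-G_p$, where
\[
F=\sum_{j=1}^{m-1}\frac jm\,\theta_{-j},\qquad G_p=\sum_{k=1}^{m-1}\frac km\,\theta_{p+k}.
\]
For each $d$ there are at most $m$ pairs with $j+k+p=d$, and each has $jk/m^2\le\min(d^2/m^2,1)$. So $|\Cov(F,G_p)|\le w(m)$. By negative association, $\Cov(\mathbf 1_{F>x},\mathbf 1_{G_p>y})\le0$ for all $x,y$. Integrating against the derivatives of $\mathbf e(-x)$ and $\mathbf e(-y)$, as in Newman \cite{New84}, gives
\begin{equation}\label{decouple}
\big|\Ex\,\mathbf e(X_p)-\Ex\,\mathbf e(-F)\;\Ex\,\mathbf e(-G_p)\big|\le4\pi^2|\Cov(F,G_p)|\le4\pi^2w(m).
\end{equation}
By rotation invariance, the product in \eqref{decouple} does not depend on $p$. Combining \eqref{phase} and \eqref{decouple} for $p=0$ and $p=1$ yields
\[
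2\sin\pi\rho=|\mathbf e(\rho(m+1))-\mathbf e(\rho m)|\le16\pi^2w(m).
\]

\emph{Summing over scales.} Let $m$ run over the powers of $2$ that are at most $\ell$. There are more than $\log_2\ell$ of them. Summing two geometric series gives $\sum_m\min(|d|^2/m,m)\le4\min(|d|,\ell)$. Therefore
\[
\frac{\sin\pi\rho}{8\pi^2}\,\log_2\ell\ \le\ \sum_mw(m)\ \le\ 4\Var\big(H(\ell)-H(0)\big). \qedhere
\]
\end{proof}

\end{document}
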